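\documentclass[11pt,a4paper]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathrsfs,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\TV}{\mathbf{TV}}

\title{\textbf{The first moment phenomenon on Wiener chaos}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the fourth moment in the Nualart--Peccati theorem can be replaced by the absolute moment of any real order $p\geq1$, $p\neq2$, or by the entropy $E[F^2\log F^2]$. In particular, a multiple Wiener--It\^o integral $F$ of unit variance satisfies $E|F|\leq\sqrt{2/\pi}$, and its total variation distance to the Gaussian law is at most an absolute constant times the square root of the gap. This gives a necessary and sufficient condition for the central limit theorem in chaoses of unbounded order, where the fourth moment condition is not necessary. It also shows that a random variable bounded by one has weight at most $2/\pi$ on each nonconstant chaos. The proofs rest on an exact representation of $E[\varphi(F)]-E[\varphi(N)]$, for $N$ standard Gaussian and $\varphi$ even, obtained by deforming the underlying real Gaussian field into a complex one.
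\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview and motivation}

This paper asks which numerical characteristics of a chaotic random variable force it to be almost Gaussian. Let $C_q$ be the $q$th Wiener chaos of a Gaussian field, let $F\in C_q$ have unit variance, and let $N\sim\mathscr N(0,1)$. The \emph{fourth moment theorem} of Nualart and Peccati \cite{NuPe} says that, for fixed $q$, a sequence of such variables converges in law to $N$ exactly when its fourth moments tend to $3$. Nourdin and Peccati \cite{NP09} made this quantitative by means of the \emph{Stein factor} $\Gamma_F=\|DF\|^2/q$, where $D$ is the Malliavin derivative:
\begin{equation}\label{e:np}
\TV(F,N)\leq 2E|\Gamma_F-1|\leq\frac2{\sqrt3}\sqrt{E[F^4]-3}.
\end{equation}

The conclusion of this theorem has been strengthened many times. Nourdin, Peccati and Swan \cite{NPS} obtained convergence in relative entropy, in any dimension and with a rate; see also \cite{LNP}. Herry, Malicet and Poly \cite{HMP} proved that the densities converge with all their derivatives, and optimal local rates are given in \cite{ENP}.

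Much less is known about the hypothesis. The authors of \cite{NPS} point out that it is poorly understood why a small kurtosis should produce normality. Azmoodeh, Malicet, Mijoule and Poly \cite[Question (B)]{AMMP} ask which moment conditions ensure normal convergence. Building on the spectral approach of \cite{Led,ACP}, they show that $4$ can be replaced by any larger \emph{even integer}, and Naganuma \cite{Nag} treats further pairs of even moments. All these arguments use that a polynomial of degree $k$ in $F$ has no component beyond the chaos of order $kq$. Functions such as $|F|$ or $|F|^3$ have no such property, and we know of no earlier criterion on a general chaos with an exponent that is not an even integer.

We show that the phenomenon needs neither polynomials nor high moments. For $F$ of unit variance and $p\geq1$, set
\[
\delta_p(F)=\frac{2}{p-2}\left(\frac{E|F|^p}{E|N|^p}-1\right)\quad(p\neq2),\qquad
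\delta_2(F)=E[F^2\log F^2]-E[N^2\log N^2].
\]
The second definition is the limit of the first as $p\to2$.

\begin{thm}[Moment bounds of every real order]\label{t:main}
Let $q\geq1$ and let $F\in C_q$ have unit variance. For every real $p\geq1$, one has $\delta_p(F)\geq0$ and
\begin{equation}\label{e:main}
\tfrac12\,\TV(F,N)\leq E|\Gamma_F-1|\leq K\sqrt{\delta_p(F)}.
\end{equation}
The constant $K$ depends neither on $p$ nor on $q$. One can take $K=10^5$.
\end{thm}

We have not tried to optimise $K$. For $p=4$ the theorem is \eqref{e:np}, up to the constant. For $p=2$ it says that the relative entropy of the probability measure $F^2dP$ with respect to $P$ is smallest when $F$ is Gaussian, and that almost minimisers are almost Gaussian. For $p=1$ it reads
\begin{equation}\label{e:first}
E|F|\leq\sqrt{\frac2\pi},\qquad
\TV(F,N)^2\leq 4\sqrt{2\pi}\,K^2\left(\sqrt{\frac2\pi}-E|F|\right).
\end{equation}

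The case $p=1$ has a consequence that higher moments cannot give. When variances are bounded, convergence in law implies convergence of the first absolute moments, without any use of hypercontractivity. The order of the chaos may therefore vary freely.

\begin{thm}[First moment theorem]\label{t:clt}
Let $(q_n)$ be any sequence of positive integers, and let $F_n\in C_{q_n}$ have unit variance. The following are equivalent as $n\to\infty$:
\begin{itemize}
\item[\rm(i)] $F_n$ converges in law to $N$;
\item[\rm(ii)] $E|F_n|\to\sqrt{2/\pi}$;
\item[\rm(iii)] $\|DF_n\|^2/q_n\to1$ in $L^1$;
\item[\rm(iv)] $\TV(F_n,N)\to0$.
\end{itemize}
\end{thm}

For bounded orders, the equivalence of (i), (iii) and (iv) is contained in \cite{NOL,NP09}, where it is proved through the fourth moment. For unbounded orders, (i) can hold while every moment of order greater than two diverges (Example \ref{ex:unb}). Theorem \ref{t:clt} shows that the Malliavin--Stein condition (iii) remains necessary in that regime. Quantitatively, \eqref{e:first} gives
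\[
\TV(F,N)^2\leq4\sqrt{2\pi}\,K^2\,\mathbf W_1(F,N)
\]
on all chaoses at once.

Theorem \ref{t:main} is a special case of a comparison principle, proved in Section \ref{s:main}: one has $E[\varphi(F)]\geq E[\varphi(N)]$ for every even $\varphi$ whose second derivative is nondecreasing on $(0,\infty)$. Unless $\varphi$ is quadratic, the gap controls the total variation distance. In the same section we deduce that the multidimensional entropic limit theorem of \cite{NPS} is governed by a single moment of any order $p\geq1$, $p\neq2$. We also compute the exact norm of the chaotic projections from $L^\infty$ to $L^2$.

For a decoupled chaos, the sign of $\delta_p(F)$ follows from Jensen's inequality, because $F$ is then a scale mixture of Gaussian variables. This is not true of a general chaos, as $N^2-1$ shows. Our argument instead uses a family of complex Gaussian fields indexed by the unit disc. The same family, with the same heat operators, underlies the complex-time Segal--Bargmann transform \cite{DHK}. Monotone Gaussian flows with complex parameters appear in Janson's proof of complex hypercontractivity \cite{Jan}. Closest in spirit is the correlation inequality of Barthe and Cordero-Erausquin \cite{BCE}, in which circular symmetry gives a sign to a second derivative along the Ornstein--Uhlenbeck flow. Our positivity condition on test functions is a form of bisubharmonicity, a notion used for sharp Khinchin inequalities in \cite{BC}. We have not found the identities of Lemma \ref{l:key} and Theorem \ref{t:rep} in the literature. Our method does not cover $0<p<1$, and we leave that range open.

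\medskip
\noindent\textbf{Remark on notation.} We write $\TV(X,Y)=\sup_A|P(X\in A)-P(Y\in A)|$. The $1$-Wasserstein distance is $\mathbf W_1$, and $D(X\|Y)$ is the relative entropy. The letters $N$ and $\mathbf e$ denote a standard Gaussian and a standard exponential variable, independent of each other and of everything else. For $w=x+iy$ we use $\partial_w=\frac12(\partial_x-i\partial_y)$ and $\partial_{\bar w}=\frac12(\partial_x+i\partial_y)$, also written as subscripts. A function is \emph{tempered} if it is smooth and if it and all its derivatives grow at most polynomially.

\subsection{Illustration of the method for the first and fourth moments}

This subsection is informal and is not used in the proofs. Integration by parts gives
\[
E[F^4]-3=3\,E\big[(\Gamma_F-1)(F-iN)^2\big],\qquad
1-\frac{E|F|}{E|N|}=\frac12\,E\left[(\Gamma_F-1)\frac{F-iN}{F+iN}\right].
\]
Both right-hand sides are multiples of $E[(\Gamma_F-1)\Theta(F+iN)]$, with $\Theta(w)=\bar w^2$ and $\Theta(w)=\bar w/w$ respectively. Both functions satisfy
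\begin{equation}\label{e:equi}
\Theta(e^{i\theta}w)=e^{-2i\theta}\Theta(w),\qquad\theta\in\R.
\end{equation}

Now replace each real Gaussian coordinate by a complex one $\xi$, with $E|\xi|^2=1$ and $E[\xi^2]=\tau$, where $|\tau|\leq1$. The expectation above becomes a function of $\tau$. The Stein factor extends holomorphically, so a derivative in $\bar\tau$ does not act on it. The action on the other factor produces the complex conjugate of the centred Stein factor, multiplied by $\Theta_{\bar w\bar w}$. A squared modulus therefore appears. Since $F$ lies in a single chaos, the problem is invariant under rotations of the disc, and one can integrate along a radius. The result is
\[
E[(\Gamma_F-1)\Theta(F+iN)]\geq0\qquad\text{whenever }\Theta_{\bar w\bar w}\geq0.
\]
For the fourth moment, $\Theta_{\bar w\bar w}$ is the constant $2$. For the first moment, it is $\pi$ times the Dirac mass at the origin. Other radial positive measures give the other moments.

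\subsection{Plan}

Section \ref{s:fin} proves the representation formula and the resulting bound for polynomials in finitely many Gaussian variables. Section \ref{s:gauss} recalls the facts we need about Wiener chaos. Section \ref{s:main} contains the general comparison theorem, the proofs of Theorems \ref{t:main} and \ref{t:clt}, and the applications.

\section{Moment bounds via complex interpolation and Stein factors}\label{s:fin}

\subsection{Hermite polynomials and Stein factors}

Let $X$ be a standard Gaussian vector in $\R^n$. Write $\Lambda=\sum_k\partial_k^2$ and $L=\Lambda-x\cdot\nabla$, and let $P_t=e^{tL}$ be the Ornstein--Uhlenbeck semigroup. Throughout this section, $Q$ is a real homogeneous polynomial of degree $q\geq1$ and
\[
f=e^{-\Lambda/2}Q,\qquad F=f(X),\qquad E[F^2]=1.
\]
The operator $e^{-\Lambda/2}$ maps a monomial $x^\alpha$ to the product of Hermite polynomials $\prod_kH_{\alpha_k}(x_k)$. So $F$ is a general normalised element of the $q$th chaos of $X$, and $Lf=-qf$. Put
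\[
u=\frac1q\sum_{k=1}^n(\partial_kf)^2-1,\qquad U=u(X)=\Gamma_F-1.
\]
All polynomials are extended holomorphically to $\CC^n$. In particular, the squares in $u$ are not squared moduli. From $Lf=-qf$ one obtains, for tempered $g$,
\begin{equation}\label{e:stein}
E[Fg(F)]=E[(1+U)g'(F)].
\end{equation}
Note that $U\geq-1$ and $E[U]=0$.

\subsection{Elliptic Gaussian laws and a key lemma}

For $\tau\in\CC$ with $|\tau|\leq1$, let $\nu_\tau$ be the law of a centred Gaussian variable $\xi$ in $\CC\simeq\R^2$ such that $E|\xi|^2=1$ and $E[\xi^2]=\tau$. Thus $\nu_1$ is the law of $N$, $\nu_{-1}$ is the law of $iN$, and $\nu_0$ is rotation invariant. The Fourier transform is
\[
\int e^{i(\alpha z+\bar\alpha\bar z)}\,\nu_\tau(dz)=\exp\left(-|\alpha|^2-\tfrac12\tau\alpha^2-\tfrac12\bar\tau\bar\alpha^2\right).
\]
Hence, for $|\tau|<1$, the density of $\nu_\tau$ is annihilated by $\partial_{\bar\tau}-\frac12\partial_{\bar z}^2$. Integrating by parts gives, for tempered $v$,
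\begin{equation}\label{e:heat}
\partial_{\bar\tau}\int v\,d\nu_\tau=\frac12\int v_{\bar z\bar z}\,d\nu_\tau .
\end{equation}

For $0<s\leq1$, let $W\sim\nu_0^{\otimes n}$ and $\zeta_s\sim\nu_{-s}$ be independent of each other and of $X$. Define
\begin{equation}\label{e:interp}
Y_s=X+\sqrt{s^{-1/q}-1}\;W,\qquad F_s=\sqrt s\,f(Y_s),\qquad U_s=u(Y_s).
\end{equation}

\begin{lemma}[Key Lemma]\label{l:key}
Let $\Theta:\CC\to\CC$ be tempered and satisfy \eqref{e:equi}. Then
\begin{equation}\label{e:key}
E\big[U\,\Theta(F+iN)\big]=\int_0^1 s\,E\Big[\Theta_{\bar w\bar w}(F_s+\zeta_s)\,|U_s|^2\Big]ds .
\end{equation}
\end{lemma}

\begin{proof}
Consider the following holomorphic polynomials in $(\tau,z)\in\CC\times\CC^n$:
\[
f_\tau=e^{-\tau\Lambda/2}Q,\qquad B_\tau=\sum_{k}(\partial_kf_\tau)^2-q\tau^{q-1}.
\]
One has $f_1=f$, $B_1=qu$ and $\partial_\tau f_\tau=-\frac12\Lambda f_\tau$. The homogeneity of $Q$ gives, for $c\in\CC\setminus\{0\}$,
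\begin{equation}\label{e:scale}
f_{c^2\tau}(cz)=c^qf_\tau(z),\qquad B_{c^2\tau}(cz)=c^{2q-2}B_\tau(z).
\end{equation}
For $|\tau|\leq1$, let $E_\tau$ be the expectation under which $(Z,\zeta)$ has law $\nu_\tau^{\otimes n}\otimes\nu_{-\tau^q}$, and set
\[
A(\tau)=E_\tau\big[\Theta(f_\tau(Z)+\zeta)\,B_\tau(Z)\big].
\]
This function is continuous on the closed disc and smooth in its interior, where one may differentiate under the integral sign. Moreover, $A(1)=qE[U\Theta(F+iN)]$.

\smallskip\noindent\emph{Step 1: differentiation.} The factor $B_\tau(z)$ is annihilated by $\partial_{\bar\tau}$ and by every $\partial_{\bar z_k}$. By \eqref{e:heat} and the chain rule, $\partial_{\bar\tau}A$ is the expectation of $B_\tau(Z)$ times the sum of the three terms
\[
-\tfrac12\,\Theta_{\bar w}\,\overline{\Lambda f_\tau},\qquad
\tfrac12\,\Theta_{\bar w}\,\overline{\Lambda f_\tau}+\tfrac12\,\Theta_{\bar w\bar w}\sum_k\overline{(\partial_kf_\tau)^2},\qquad
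-\tfrac12\,q\bar\tau^{\,q-1}\,\Theta_{\bar w\bar w}.
\]
They come respectively from the integrand, the law of $Z$ and the law of $\zeta$. Adding them,
\begin{equation}\label{e:dbar}
\partial_{\bar\tau}A(\tau)=\tfrac12E_\tau\big[\Theta_{\bar w\bar w}(f_\tau(Z)+\zeta)\,|B_\tau(Z)|^2\big].
\end{equation}

\smallskip\noindent\emph{Step 2: rotation.} Let $|c|=1$. The law of $(cZ,c^q\zeta)$ under $E_\tau$ is the law of $(Z,\zeta)$ under $E_{c^2\tau}$. By \eqref{e:scale} and \eqref{e:equi},
\[
A(c^2\tau)=c^{-2q}c^{2q-2}A(\tau)=c^{-2}A(\tau).
\]
Therefore $\tau A(\tau)=a(|\tau|)$, where $a(r)=rA(r)$. Applying $\partial_{\bar\tau}$ at a point $r\in(0,1)$ gives $a'(r)=2r\,\partial_{\bar\tau}A(r)$. Since $a(0)=0$, we deduce from \eqref{e:dbar} that
\begin{equation}\label{e:radial}
A(1)=\int_0^1r\,E_r\big[\Theta_{\bar w\bar w}(f_r(Z)+\zeta)\,|B_r(Z)|^2\big]dr.
\end{equation}

\smallskip\noindent\emph{Step 3: change of variables.} Put $s=r^q$. Under $E_r$, the pair $(Z,\zeta)$ has the law of $(\sqrt r\,Y_s,\zeta_s)$. By \eqref{e:scale}, $f_r(\sqrt r\,Y_s)=F_s$ and $B_r(\sqrt r\,Y_s)=qr^{q-1}U_s$. Since $qr^{2q-1}dr=s\,ds$, dividing \eqref{e:radial} by $q$ gives \eqref{e:key}.
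\end{proof}

\subsection{A representation formula}

We now choose $\Theta$ so that the left-hand side of \eqref{e:key} is a prescribed moment gap.

\begin{thm}\label{t:rep}
Let $\varphi:\R\to\R$ be even, with $\varphi''(x)=h(x^2)$ for a tempered function $h$ on $[0,\infty)$. Set $m(\rho)=E[h(\rho+N^2)]$ for $\rho\geq0$. Then
\begin{equation}\label{e:rep}
E[\varphi(F)]-E[\varphi(N)]=\frac12\int_0^1s\,E\Big[m'\big(|F_s+\zeta_s|^2\big)\,|U_s|^2\Big]ds.
\end{equation}
\end{thm}

\begin{proof}
Let $M(\rho)=\frac12\int_0^\rho(m(t)-m(0))\,dt$ and
\[
\Theta(w)=\frac{M(|w|^2)}{w^2}=\bar w^2\int_0^1(1-t)M''(t|w|^2)\,dt .
\]
This function is tempered and satisfies \eqref{e:equi}. Moreover,
\begin{equation}\label{e:theta}
2w\,\Theta_{\bar w}=m(|w|^2)-m(0),\qquad 2\,\Theta_{\bar w\bar w}=m'(|w|^2).
\end{equation}
The right-hand sides of \eqref{e:key} and \eqref{e:rep} thus agree. It remains to identify the left-hand sides.

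For tempered $v$ on $\CC$, write $\Pi v(x)=E[v(x+iN)]$, and let $\chi=\Pi\Theta$. This function is even, because $\Theta(-w)=\Theta(w)$. Gaussian integration by parts gives $\Pi(y-\partial_y)v=0$, which has two consequences. First,
\[
\Pi(\bar w-2\partial_w)v=(x-\partial_x)\Pi v=\Pi(w-2\partial_{\bar w})v.
\]
Second, the planar Ornstein--Uhlenbeck operator $\mathcal L=4\partial_w\partial_{\bar w}-w\partial_w-\bar w\partial_{\bar w}$ satisfies $\Pi\mathcal L\Theta=\chi''-x\chi'$.

Differentiating \eqref{e:equi} at $\theta=0$ gives $2\Theta+w\Theta_w=\bar w\Theta_{\bar w}$. Hence $(2-\mathcal L)\Theta=2(\bar w-2\partial_w)\Theta_{\bar w}$. Applying $\Pi$ and using \eqref{e:theta},
\[
2\chi+x\chi'-\chi''=2\,\Pi(w-2\partial_{\bar w})\Theta_{\bar w}
=E\big[(m-2m')(x^2+N^2)\big]-m(0).
\]
The sum of two independent copies of $N^2$ is exponential with mean $2$. The last expectation therefore equals
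\[
\int_0^\infty(h-2h')(x^2+t)\,\tfrac12e^{-t/2}dt=h(x^2)=\varphi''(x).
\]

Now let $g(x)=\int_0^x\chi$ and $\psi(x)=xg(x)-g'(x)$. Then $\psi$ is even, $E[\psi(N)]=0$, and $\psi''=2\chi+x\chi'-\chi''=\varphi''-m(0)$. These three properties force
\[
\psi(x)=\varphi(x)-E[\varphi(N)]-\tfrac12m(0)(x^2-1).
\]
Since $E[F^2]=1$, identity \eqref{e:stein} yields
\[
E[\varphi(F)]-E[\varphi(N)]=E[\psi(F)]=E[U\chi(F)]=E[U\,\Theta(F+iN)].\qedhere
\]
\end{proof}

\subsection{A general bound}

If $h$ is nondecreasing, the integrand in \eqref{e:rep} is nonnegative. To get a quantitative statement, we must pass from $U_s$ back to $U$ in the presence of a weight. No moment of $F$ beyond the second can be used, since the constants must not depend on $q$.

\begin{lemma}\label{l:low}
For $0<s\leq1/20$,
\[
E\Big[|U_s|^2e^{-2|F_s|^2}\Big]\geq\frac{e^{-10}}{80}\,(E|U|)^2.
\]
\end{lemma}

\begin{proof}
Let $\eta=E[U^+]=E[U^-]=\frac12E|U|$. We may assume that $\eta>0$.

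\smallskip\noindent\emph{Step 1: return to the real field.} Put $V_s=E[\,|F_s|^2\mid X]$. For fixed $x\in\R^n$ and $z\in\CC^n$, the function $c\mapsto\log|u(x+cz)|$ is subharmonic on $\CC$. The law of $W$ is invariant under multiplication by $e^{i\theta}$, so $E[\log|U_s|\mid X]\geq\log|U|$. Jensen's inequality for the exponential then gives
\begin{equation}\label{e:jensen}
E\big[\,|U_s|^2e^{-2|F_s|^2}\mid X\big]\geq U^2e^{-2V_s}.
\end{equation}

\smallskip\noindent\emph{Step 2: control of $V_s$.} Write $s^{1/q}=r=e^{-2t}$. The monomials $W^\alpha$ are orthogonal with squared norms $\alpha!$, so Taylor's formula gives
\[
V_s=\sum_\alpha\frac{(1-r)^{|\alpha|}\,r^{q-|\alpha|}}{\alpha!}\,(\partial^\alpha f(X))^2.
\]
On the other hand, expanding $y\mapsto f(\sqrt r\,x+\sqrt{1-r}\,y)$ in Hermite polynomials gives
\[
P_t(f^2)=\sum_\alpha\frac{(1-r)^{|\alpha|}}{\alpha!}\,(P_t\partial^\alpha f)^2 .
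\]
Since $P_t\partial^\alpha f=r^{(q-|\alpha|)/2}\partial^\alpha f$, we conclude that $V_s=P_t(f^2)(X)$. Now $(L+2q)(f^2-1)=2qu$ and $e^{-2qt}=s$. By Duhamel's formula,
\[
V_s=1-s+sF^2+R_s,\qquad R_s=\int_0^t2qe^{-2q(t-t')}P_{t'}u(X)\,dt'.
\]
As $E[(P_{t'}u(X))^+]\leq\eta$, we have $E[R_s^+]\leq\eta$. The event $\mathcal G=\{R_s\leq4\}$ thus satisfies
\begin{equation}\label{e:good}
P(\mathcal G^c)\leq\eta/4,\qquad V_s\leq5+sF^2\ \text{ on }\mathcal G.
\end{equation}

\smallskip\noindent\emph{Step 3: a truncated exponential moment.} Define
\[
b(x)=\frac\eta5\,e^{2sx^2},\qquad v=\frac b{1+b},\qquad g(x)=\frac{v(x)-v(0)}x.
\]
The function $g$ is tempered. Since $v\geq v(0)$, it satisfies $g'(x)\leq v'(x)/x\leq4s\,v(x)\leq v(x)/5$. Using \eqref{e:stein}, together with $1+U\geq0$ and $0\leq v\leq1$, we get
\[
E[v(F)]-v(0)=E[(1+U)g'(F)]\leq\tfrac15\big(E[v(F)]+\eta\big).
\]
Since $v(0)\leq\eta/5$, it follows that $E[v(F)]\leq\eta/2$.

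\smallskip\noindent\emph{Step 4: conclusion.} For $0\leq a\leq1$ and $b>0$,
\[
a\leq\frac{a^2}b+\frac b{1+b}.
\]
Indeed, $a-a^2/b$ is at most $b/4$ if $b\leq3$, and at most $1-1/b$ if $b>3$. Apply this on $\mathcal G$ with $a=U^-$ and $b=b(F)$, and use $U^-\leq1$ on $\mathcal G^c$. This gives
\[
\eta\leq\frac\eta4+\frac5\eta\,E\big[U^2e^{-2sF^2}\mathbf 1_{\mathcal G}\big]+\frac\eta2 .
\]
The expectation is therefore at least $\eta^2/20$. By \eqref{e:good}, $E[U^2e^{-2V_s}]\geq e^{-10}\eta^2/20$, and \eqref{e:jensen} completes the proof.
\end{proof}

For an even function $\varphi$ with $\varphi''(x)=h(x^2)$, define
\begin{equation}\label{e:lambda}
\lambda(\varphi)=E\big[h(N^2+\mathbf e/2)-h(N^2)\big].
\end{equation}

\begin{prop}\label{p:fin}
In Theorem \ref{t:rep}, assume that $h$ is nondecreasing. Then, with $c_0=2\cdot10^{-10}$,
\[
E[\varphi(F)]-E[\varphi(N)]\geq c_0\,\lambda(\varphi)\,(E|U|)^2 .
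\]
\end{prop}

\begin{proof}
We have $m'\geq0$. The real and imaginary parts of $\zeta_s$ are independent, with variances $(1-s)/2$ and $(1+s)/2$. For $s\leq1/2$, the density of $\zeta_s$ is thus at least $\pi^{-1}e^{-2|z|^2}$. Hence, for $w\in\CC$ and with $dz$ the area measure,
\[
E\big[m'(|w+\zeta_s|^2)\big]\geq\frac1\pi\int_{\CC}m'(|z|^2)e^{-2|z-w|^2}dz
\geq e^{-2|w|^2}\int_0^\infty m'(\rho)e^{-2\rho}d\rho.
\]
The second inequality follows by averaging over $z$ and $-z$. The last integral equals $E[m(\mathbf e/2)]-m(0)=\lambda(\varphi)$. Restricting \eqref{e:rep} to $s\leq1/20$ and applying Lemma \ref{l:low}, we obtain the claim with the constant $\frac12\cdot\frac1{800}\cdot\frac{e^{-10}}{80}>c_0$.
\end{proof}

\section{Gaussian spaces and Wiener chaos}\label{s:gauss}

Let $\mathbf G=(G_i)_{i\geq1}$ be a sequence of independent standard Gaussian variables. The chaos $C_q$ is the closed span in $L^2$ of the products $\prod_iH_{\alpha_i}(G_i)$ with $|\alpha|=q$, and $J_q$ is the orthogonal projection onto $C_q$. The Malliavin derivative $DF$ is the gradient with respect to $\mathbf G$, with values in $\ell^2$. We use the following standard facts, all of which can be found in \cite{NPbook}.

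\begin{itemize}
\item[(W1)] For $F\in C_q$, one has $E\|DF\|^2=qE[F^2]$.
\item[(W2)] On a finite sum of chaoses, all $L^p$ norms with $1\leq p<\infty$ are equivalent. The constants depend only on the exponents and on the largest order.
\item[(W3)] If $F\in C_q$ has unit variance, then
\[
\TV(F,N)\leq2E|\Gamma_F-1|,\qquad 0\leq E[F^4]-3\leq3q\,E[(\Gamma_F-1)^2].
\]
\item[(W4)] (Peccati and Tudor \cite{PT}.) For random vectors with identity covariance and components in chaoses of fixed orders, componentwise convergence in law to $N$ implies joint convergence to a standard Gaussian vector.
\end{itemize}

For the entropic application we also need \cite[Theorem 4.1 and Corollary 4.2]{NPS}, in the following form.

\begin{thm}[Nourdin, Peccati and Swan]\label{t:nps}
Fix $d,q_1,\dots,q_d\geq1$. Let $F_n=(F_{1,n},\dots,F_{d,n})$ have identity covariance, with $F_{i,n}\in C_{q_i}$. Let $Z\sim\mathscr N_d(0,I_d)$ and $\Delta_n=E\|F_n\|^4-E\|Z\|^4$. Then the conditions $\Delta_n\to0$, $F_n\to Z$ in law, and $D(F_n\|Z)\to0$ are equivalent. When they hold, $D(F_n\|Z)=O(\Delta_n|\log\Delta_n|)$.
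\end{thm}

\section{Moment theorems on a Gaussian space}\label{s:main}

\subsection{Main results}

Let $\mathscr C$ be the class of functions
\[
\varphi(x)=\varphi(0)+\int_0^{|x|}(|x|-y)\,h(y^2)\,dy,
\]
where $h:(0,\infty)\to\R$ is nondecreasing and grows at most polynomially at infinity, and $y\mapsto h(y^2)$ is integrable near $0$. For $\varphi\in\mathscr C$, the number $\lambda(\varphi)$ in \eqref{e:lambda} is finite. It is strictly positive unless $h$ is constant.

\begin{thm}[Comparison principle]\label{t:comp}
Let $q\geq1$ and let $F\in C_q$ have unit variance. For every $\varphi\in\mathscr C$,
\begin{equation}\label{e:comp}
E[\varphi(F)]-E[\varphi(N)]\geq c_0\,\lambda(\varphi)\,\big(E|\Gamma_F-1|\big)^2,\qquad c_0=2\cdot10^{-10}.
\end{equation}
In particular, $E[(|F|-t)_+^2]\geq E[(|N|-t)_+^2]$ for every $t\geq0$.
\end{thm}

The next statement replaces the fourth moment in Theorem \ref{t:nps} by a moment of arbitrary order.

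\begin{cor}[Entropic limit theorems]\label{c:ent}
Let $F_n$ and $Z$ be as in Theorem \ref{t:nps}, and fix $p\geq1$.
\begin{itemize}
\item[\rm(a)] $D(F_n\|Z)\to0$ if and only if $\sum_i\delta_p(F_{i,n})\to0$. For $p=1$, this condition reads $E\sum_i|F_{i,n}|\to d\sqrt{2/\pi}$.
\item[\rm(b)] Suppose that $q_1=\dots=q_d=q\geq2$ and $p\neq2$. Set
\[
\varepsilon_n=\frac2{p-2}\left(\frac{E\|F_n\|^p}{E\|Z\|^p}-1\right).
\]
Then $0\leq\Delta_n\leq K_q\,d(d+2)\,\varepsilon_n$, where $K_q$ depends only on $q$. If $\varepsilon_n\to0$, then $D(F_n\|Z)=O(\varepsilon_n|\log\varepsilon_n|)$.
\end{itemize}
\end{cor}

By duality, the first moment inequality is a statement about bounded functionals.

\begin{cor}[A $2/\pi$ theorem at every level]\label{c:level}
For every $q\geq1$,
\[
\sup\big\{E[(J_qY)^2]:\ |Y|\leq1\big\}=\frac2\pi .
\]
Moreover, let $(q_n)$ be any sequence of positive integers. If $|Y_n|\leq1$ and $E[(J_{q_n}Y_n)^2]\to2/\pi$, then $J_{q_n}Y_n/\|J_{q_n}Y_n\|_2$ converges to $N$ in total variation.
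\end{cor}

\begin{rem}
For $q=1$ the bound is elementary. It is the Gaussian form of the $2/\pi$ theorem for Boolean functions with small influences \cite{KKMO}.
\end{rem}

\begin{example}\label{ex:unb}
Let $A_n\in C_n$ be a normalised sum of independent copies of $G_1\cdots G_n$, built from the variables $G_i$ with $i>n$. With enough copies, $A_n\to N$ in law. Then
\[
F_n=\sqrt{1-1/n}\;A_n+n^{-1/2}G_1\cdots G_n\in C_n
\]
has unit variance and converges in law to $N$. By Jensen's inequality, $E|F_n|^p\geq n^{-p/2}(E|N|^p)^n$, which tends to infinity for every $p>2$. So no moment of order $p>2$ can replace the first moment in Theorem \ref{t:clt}.
\end{example}

\subsection{Proof of Theorem \ref{t:comp}}

Assume first that $F$ depends on finitely many $G_i$. Let $\beta$ be a smooth probability density supported in $[1,2]$, and put
\[
h_k(\rho)=\int h(\rho+t/k)\,\beta(t)\,dt,\qquad k\geq1.
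\]
Each $h_k$ is tempered and nondecreasing on $[0,\infty)$. Moreover, $h\leq h_k\leq h(\cdot+2)$ on $(0,\infty)$, and $h_k\to h$ almost everywhere. Let $\varphi_k\in\mathscr C$ correspond to $h_k$, with $\varphi_k(0)=\varphi(0)$. By dominated convergence, $\lambda(\varphi_k)\to\lambda(\varphi)$, and $\varphi_k\to\varphi$ pointwise under a common polynomial bound. Proposition \ref{p:fin} applies to $\varphi_k$, and \eqref{e:comp} follows in the limit.

For general $F\in C_q$, let $F^{(n)}$ be $E[F\mid G_1,\dots,G_n]$ divided by its $L^2$ norm, which is nonzero for large $n$. Then $F^{(n)}\in C_q$ and $F^{(n)}\to F$ in $L^2$. By (W2) the convergence holds in every $L^p$, so $E[\varphi(F^{(n)})]\to E[\varphi(F)]$. By (W1), $\Gamma_{F^{(n)}}\to\Gamma_F$ in $L^1$. This proves \eqref{e:comp}. The last assertion is the case $h=2\cdot\mathbf 1_{(t^2,\infty)}$. \qed

\subsection{Proofs of Theorems \ref{t:main} and \ref{t:clt}}

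\begin{proof}[Proof of Theorem \ref{t:main}]
Let $p>1$ with $p\neq2$, and put $a=p/2-1>-1/2$. Consider $\varphi(x)=|x|^p/(aE|N|^p)$, for which $E[\varphi(F)]-E[\varphi(N)]=\delta_p(F)$. Since $E|N|^p=(p-1)E|N|^{p-2}$, it corresponds to
\[
h(\rho)=\frac{p\,\rho^a}{a\,E|N|^{2a}}.
\]
This function is increasing whatever the sign of $a$, so $\varphi\in\mathscr C$.

We claim that $\lambda(\varphi)\geq1/2$. Let $T$ be independent of $\mathbf e$, with the law of $N^2$ reweighted by $|N|^{2a}/E|N|^{2a}$. Then $E[T]=p-1$ and
\[
\lambda(\varphi)=p\,E\left[\frac{S^a-1}a\right],\qquad S=1+\frac{\mathbf e}{2T}.
\]
The map $a\mapsto(S^a-1)/a$ is nondecreasing. Hence
\[
\frac{S^a-1}a\geq2(1-S^{-1/2})\geq1-\frac1S=\frac{\mathbf e}{\mathbf e+2T}.
\]
By the Cauchy--Schwarz inequality,
\[
E\left[\frac{\mathbf e}{\mathbf e+2T}\right]\geq\frac{E[\mathbf e]^2}{E[\mathbf e(\mathbf e+2T)]}=\frac1{2p},
\]
which proves the claim.

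Theorem \ref{t:comp} now gives $\delta_p(F)\geq10^{-10}(E|\Gamma_F-1|)^2$. The map $p\mapsto\delta_p(F)$ is continuous on $[1,\infty)$, so the same bound holds for $p=1$ and $p=2$. The first inequality in \eqref{e:main} is (W3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:clt}]
The sequence $(F_n)$ is bounded in $L^2$, hence uniformly integrable, so (i) implies (ii). Theorem \ref{t:main} with $p=1$ shows that (ii) implies (iii) and that (iii) implies (iv). Finally, (iv) implies (i).
\end{proof}

\subsection{Proofs of Corollaries \ref{c:ent} and \ref{c:level}}

\begin{proof}[Proof of Corollary \ref{c:ent}]
(a) The terms $\delta_p(F_{i,n})$ are nonnegative. If their sum tends to zero, each component converges in law to $N$ by Theorem \ref{t:main}. Then (W4) and Theorem \ref{t:nps} give $D(F_n\|Z)\to0$. Conversely, $D(F_n\|Z)\to0$ implies convergence in law, and (W2) provides the uniform integrability needed for $\delta_p(F_{i,n})\to0$.

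(b) Let $F\in C_q$ have unit variance. The variable $\Gamma_F-1$ lies in the sum of the chaoses of order at most $2q-2$. By (W3), (W2) and Theorem \ref{t:main}, there is a constant $K_q$ such that
\[
0\leq E[F^4]-3\leq3K_q\,\delta_p(F).
\]
Apply this to $F=\langle\theta,F_n\rangle$, and average over $\theta$ uniform on the unit sphere of $\R^d$. The average of $|\langle\theta,x\rangle|^p$ is $\|x\|^pE|N|^p/E\|Z\|^p$. Thus $\delta_p(F)$ averages to $\varepsilon_n$, while $E[F^4]-3$ averages to $3\Delta_n/(d(d+2))$. This proves the inequality. The entropic rate follows from Theorem \ref{t:nps}, since $x|\log x|$ is increasing near $0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:level}]
Let $|Y|\leq1$ with $J_qY\neq0$, and put $F=J_qY/\|J_qY\|_2$. By \eqref{e:first},
\[
\|J_qY\|_2=E[YF]\leq E|F|\leq\sqrt{2/\pi}.
\]
This is the upper bound. Together with Theorem \ref{t:clt}, the same chain of inequalities gives the statement about $(Y_n)$. For the lower bound, take $F_k=(k\,q!)^{-1/2}\sum_{i\leq k}H_q(G_i)$ and $Y_k=\operatorname{sign}F_k$. Then $\|J_qY_k\|_2\geq E|F_k|$, which tends to $\sqrt{2/\pi}$ by the classical central limit theorem.
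\end{proof}

\end{document}
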